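# Isolated singularities of $(-\Delta)^\sigma u=u^p$ at higher order: exact asymptotics, a counterexample, and the critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yang and Zou proved that for $0<\sigma<1$ and $\frac n{n-2\sigma}<p<\frac{n+2\sigma}{n-2\sigma}$, every nonremovable isolated singularity of $(-\Delta)^\sigma u=u^p$ is asymptotic to the homogeneous solution. We prove this for all $\sigma\le4$, and for every order $0<\sigma<n/2$ when $n\le26$. We also show that it is false in general: $\Delta^{120}u=u^2$ has a positive log-periodic, nonhomogeneous solution in $\mathbb R^{510}\setminus\{0\}$. At the critical exponent we classify the global singular solutions and determine the local asymptotics, with the optimal error, for $1\le\sigma\le4$, and for every $\sigma\ge1$ when $n\le26$.

## 1. Introduction

Let $n\ge2$ and $0<\sigma<n/2$. We study
$$(-\Delta)^\sigma u=u^p,\quad u\ge0\quad\text{in }B_1\setminus\{0\},\qquad \frac n{n-2\sigma}<p\le p_*:=\frac{n+2\sigma}{n-2\sigma}.\tag{1.1}$$
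A *solution* is continuous in $B_1\setminus\{0\}$, belongs to $\mathcal L_\sigma=L^1(\mathbb R^n,(1+|x|)^{-n-2\sigma}dx)$, and satisfies the equation in distributions on $B_1\setminus\{0\}$. No sign condition is imposed on lower-order Laplacians of $u$. For integer $\sigma$, positive classical solutions are integrable near $0$ [JX, Lemma 2.1], so they are covered after shrinking the ball and extending by zero. The singularity is *removable* if $u$ extends continuously to $0$.

Put
$$a=\tfrac n2-\sigma,\qquad b=\tfrac n2+\sigma,\qquad \beta=\tfrac{2\sigma}{p-1},\qquad \alpha=\beta-a\in[0,a),$$
$$\Lambda(z)=2^{2\sigma}\frac{\Gamma(\frac{b+z}2)\Gamma(\frac{b-z}2)}{\Gamma(\frac{a+z}2)\Gamma(\frac{a-z}2)},\qquad A=\Lambda(\alpha)^{1/(p-1)}.$$
Let $If=c_{n,\sigma}|x|^{-2a}*f$ be the Riesz potential inverting $(-\Delta)^\sigma$. A *global solution* is a positive continuous function on $\mathbb R^n\setminus\{0\}$ with $u=I(u^p)$. One example is $A|x|^{-\beta}$.

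### Known results

**The case $p<p_*$.** The expected behavior at a nonremovable singularity is
$$\lim_{x\to0}|x|^\beta u(x)=A.\tag{1.2}$$
This was proved by Gidas and Spruck [GS] for $\sigma=1$, by Yang and Zou [YZ] for $0<\sigma<1$, and by Yang [Y] for $\sigma=2$. Andrade and Wei [AW] treat $\sigma=3$ and raise the problem for general integer order. Huang, Li and Yang [HLY] obtained upper bounds and superharmonicity for all integer orders.

**The case $p=p_*$.** The models are now the log-periodic Fowler solutions. They were classified for $\sigma=1$ in [CGS] and for $\sigma=2$ in [FK]. Growth estimates and asymptotic symmetry are due to [CJSX] for $\sigma<1$. Jin and Xiong [JX] proved them for all orders and posed the classification as an open problem.

That problem was solved for $\sigma<1$ close to $1$ in [A+], and for $\sigma=\frac12$ by Jin, Liao and Xiong [JLX] and by Bogo [B]. A sequel to [JLX], announced there and reported in [K], covers $0<\sigma<1$. König [K] solved it for all integer orders.

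To my knowledge, neither (1.2) nor the critical classification was known for any non-integer $\sigma>1$, and (1.2) was undecided for every integer $\sigma\ge4$.

### New results

**Theorem 1.** *Let $p<p_*$, and let $u$ solve (1.1) with a nonremovable singularity. Then $u\asymp|x|^{-\beta}$ near $0$. Moreover, (1.2) holds if*
$$\sigma\le4,\qquad\text{or}\qquad n\le26,\qquad\text{or}\qquad p\ge\frac{n+2\sigma+8}{n-2\sigma+8}.\tag{1.3}$$

The last condition means $\alpha\le4$, and it is automatic if $n-2\sigma\le8$. Theorem 1 contains the theorem of [YZ].

Some restriction like (1.3) is necessary. For an integer $\sigma=m$ and $0\le j<m$, put $x_j=a-\alpha+2j$ and $y_j=a+\alpha+2j$. Define $\xi_*>0$ and $\theta_*$ by
$$\prod_j\Big(1+\frac{\xi_*^2}{x_j^2}\Big)\Big(1+\frac{\xi_*^2}{y_j^2}\Big)=p^2,\qquad \theta_*=\sum_j\Big(\arctan\frac{\xi_*}{x_j}-\arctan\frac{\xi_*}{y_j}\Big).$$

**Theorem 2.** *Let $\sigma=m$ be an integer and $\frac n{n-2m}<p<p_*$. For each integer $k\ge1$ with $2\pi k<\theta_*$ there is a global solution $|x|^{-\beta}v_k(\log|x|)$ with $v_k$ smooth, periodic and nonconstant. The $v_k$ have distinct least periods. In particular:*

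1. *(1.2) fails for $\Delta^{120}u=u^2$ in dimension $510$.*
2. *Fix $p>1$ and $\nu>2$ with $\frac\nu{\nu-2}<p<\frac{\nu+2}{\nu-2}$. If $m\to\infty$ and $n/m\to\nu$, there are at least $c\sqrt m$ such solutions for large $m$, where $c=c(p,\nu)>0$.*

**Theorem 3.** *Let $p=p_*$ and $\sigma\ge1$. Assume*
$$\sigma\le4,\qquad\text{or}\qquad n\le26,\qquad\text{or}\qquad n-2\sigma\le6.\tag{1.4}$$
*Put $E_0=-\frac\sigma nA^{p+1}$. There are positive, even, periodic functions $v_E$, indexed by their energy $E\in[E_0,0)$, with the following properties.*

1. *$v_{E_0}\equiv A$, and no two of the $v_E$ are translates of each other. The global solutions that are unbounded near $0$ are exactly the functions $|x|^{-a}v_E(\log|x|+s)$, $s\in\mathbb R$.*
2. *If $u=O(|x|^{-a})$ solves (1.1) with a nonremovable singularity, then for some $E$ and $s$*
$$u(x)=|x|^{-a}v_E(\log|x|+s)\,\big(1+O(|x|)\big).$$

The solution $A|x|^{-a}|x-e|^{-a}$ with $|e|=1$ shows that the error $O(|x|)$ is optimal. The hypothesis $u=O(|x|^{-a})$ holds under the positivity assumption of [JX], recalled in (F3) below. Some such hypothesis is needed already for $\sigma=2$ [WYY].

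I do not determine the exact order, between $4$ and $120$, at which (1.2) first fails. The critical classification for non-integer orders outside (1.4) also remains open.

### Method

We use no extension problem. All three theorems rest on the complex argument of $\Lambda$ along vertical lines.

- For Theorems 1 and 3 we correct this argument by rational multipliers. This idea comes from the Popov and Zames–Falb criteria in control theory [ZF].
- The use of radial monotonicity in Lemma 6.2 was suggested by the monotonicity formula of [FLS].
- The passage from a two-dimensional linear theory to the classification in Section 7 follows the scheme of [JLX].
- Theorem 2 uses degree theory and a count of sign changes, as for cyclic feedback systems [MS].

Besides standard elliptic regularity and functional analysis, we use the following facts.

**(F1)** $I(|x|^{-b+z})=\Lambda(z)^{-1}|x|^{-a+z}$ for $|\operatorname{Re}z|<a$. Hence, for $u=|x|^{-\beta}v(\log|x|)$, the equation $u=I(u^p)$ becomes
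$$v=K*v^p,\qquad \widehat K(\xi)=1/\Lambda(-\alpha+i\xi),\tag{1.5}$$
where $K>0$ and $\int Ke^{\delta|t|}dt<\infty$ for $\delta<a-\alpha$.

**(F2)** [CLO, L] For $p=p_*$, every global solution bounded near $0$ has the form $C(\lambda^2+|x-x_0|^2)^{-a}$.

**(F3)** [JX, Theorem 1.3] Let $p=p_*$, and let $0<u\in C(B_R\setminus\{0\})\cap L^p(B_R)$ satisfy $u=I(u^p1_{B_R})+h$ with $0<h\in C^1(B_R)$. Then $u=O(|x|^{-a})$ and $u=\bar u(|x|)(1+O(|x|))$, where $\bar u$ is the spherical mean.

**(F4)** [JX, Theorem 1.4] For $p=p_*$, equation (1.5) has a nonconstant positive periodic solution.

**(F5)** (Leray–Schauder continuation; see [M].) Let $\mathcal X$ be a Banach space and $T:[0,\infty)\times\mathcal X\to\mathcal X$ completely continuous. Let $x_0$ be an isolated fixed point of $T(0,\cdot)$ with nonzero index. Then the component of $\{x=T(\varepsilon,x)\}$ through $(0,x_0)$ is unbounded or contains another point with $\varepsilon=0$.

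We write $\tau_sf=f(\cdot+s)$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$.

## 2. Symmetry and two-sided bounds

**Lemma 2.1.** *If $u$ solves (1.1) and $R<1$, then $u^p\in L^1(B_R)$ and*
$$u=I(u^p1_{B_R})+h_R\quad\text{in }B_R\setminus\{0\},\tag{2.1}$$
*with $h_R$ smooth and bounded in $B_R$.*

*Proof.* Suppose $\int_{B_r}u\le Cr^\kappa$ for $r\le1$, where $0\le\kappa<n-\beta$. This holds for $\kappa=0$. For $\varphi$ in a bounded subset of $C_c^\infty$ we have $|(-\Delta)^\sigma\varphi|\le C(1+|x|)^{-n-2\sigma}$, and therefore
$$\Big|\int u\,(-\Delta)^\sigma[\varphi(\cdot/r)]\Big|\le Cr^{\kappa-2\sigma}.\tag{2.2}$$
Taking $\varphi$ supported in an annulus gives $\int_{B_{2r}\setminus B_r}u^p\le Cr^{\kappa-2\sigma}$. By Hölder's inequality and dyadic summation, $\kappa$ may be replaced by $n-(n-\kappa+2\sigma)/p$.

The iterates increase to $n-\beta>2\sigma$, so we may take $\kappa>2\sigma$. Then $u^p$ is integrable near $0$, and (2.2) shows that the equation holds across $0$. Thus $h_R\in\mathcal L_\sigma$ satisfies $(-\Delta)^\sigma h_R=0$ in $B_R$ and is smooth there. It is bounded because $h_R=h_{R'}+I(u^p1_{B_{R'}\setminus B_R})$ for $R<R'<1$. ∎

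**Lemma 2.2.** *Let $u$ be a global solution. If $p=p_*$, assume it is unbounded near $0$. Then $u$ is radial and nonincreasing, $|x|^{2a}u$ is nondecreasing in $|x|$, and $u\le M_0|x|^{-\beta}$ with $M_0=M_0(n,\sigma,p)$. If $p<p_*$, no global solution is bounded near $0$.*

*Proof.* We use moving spheres in integral form [L]. Let $B=B_\rho(x_0)$ with $0\notin\overline B$, and let $x^*$ be the inversion of $x$ in $\partial B$. Put $J=\rho/|x-x_0|$ and $u_B=J^{2a}u(x^*)$. The Kelvin identities give, almost everywhere in $B$,
$$u_B(x)-u(x)=\int_Bk_B(x,y)\big(J^{2(b-ap)}u_B^p-u^p\big)(y)\,dy,\qquad 0<k_B\le c_{n,\sigma}|x-y|^{-2a}.$$
Here $J>1$ and $b\ge ap$. So the bounded function $w=(u-u_B)_+$ on $B$ satisfies
$$w(x)\le C\int_{\{w>0\}}|x-y|^{-2a}w(y)\,dy.$$
Hence either $w=0$ or $|\{w>0\}|\ge\delta$, where $\delta>0$ depends only on an upper bound for $u$ in $B$. In particular, $w=0$ for small $\rho$.

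If $w=0$, the identity gives $u_B>u$ almost everywhere in $B$. This is because either $b>ap$, or $u_B$ is unbounded in $B$. For nearby radii $|\{w>0\}|$ is then small, so $w=0$ for those radii too. The condition $w=0$ is also closed, so it holds for all $\rho<|x_0|$.

If $|x|>|y|>0$, let the balls exhaust the half-space of points closer to $x$ than to $y$. This gives $u(x)\le u(y)$, so $u$ is radial and nonincreasing. For $r<R$, take $|x_0|=rR/(r+R)$ and let $\rho\uparrow|x_0|$. This gives $u(r)\le(R/r)^{2a}u(R)$. Integrating over $|y|<|x|$ in the equation gives $u(x)\ge c|x|^{2\sigma}u(x)^p$, which is the upper bound.

If $p<p_*$ and $u$ is bounded near $0$, any point can serve as the origin. Then $u$ is constant, which contradicts the upper bound. ∎

**Lemma 2.3.** *There is $\varepsilon_0=\varepsilon_0(n,\sigma,p)>0$ such that the singularity is removable whenever $\limsup_{x\to0}|x|^\beta u\le\varepsilon_0$.*

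*Proof.* Put $s=\sigma/p<\beta$ and $Tf=(2\varepsilon_0)^{p-1}I(|x|^{-2\sigma}f1_{B_R})$. For small $R$ we have $u\le Tu+C|x|^{-s}$ in $B_R$. By (F1), if $\varepsilon_0$ is small, then $Tf\le f/2$ for both $f=|x|^{-s}$ and $f=|x|^{-\beta}$. Iteration gives $u\le2C|x|^{-s}$. Thus $u^p\le C'|x|^{-\sigma}$, and (2.1) shows that $u$ is continuous at $0$. ∎

**Proposition 2.4.** *Let $u$ solve (1.1) with a nonremovable singularity. If $p=p_*$, assume $\sigma\ge1$ and $u=O(|x|^{-a})$. Then $u\asymp|x|^{-\beta}$ near $0$. If $p=p_*$, then also $u=\bar u\,(1+O(|x|))$.*

*Proof.* **Upper bound for $p<p_*$.** Suppose $x_k\to0$ and $|x_k|^\beta u(x_k)\to\infty$. Let $z_k$ maximize $(|x_k|/2-|x-x_k|)^\beta u(x)$ on $B_{|x_k|/2}(x_k)$. Put $\lambda_k=u(z_k)^{-1/\beta}$ and $w_k=\lambda_k^\beta u(z_k+\lambda_k\cdot)$. Then $w_k(0)=1$, and $w_k\le2^\beta$ on balls exhausting $\mathbb R^n$. By (2.1), on these balls $w_k=I(g_k)+o(1)$, where $g_k\ge0$ everywhere and $g_k=w_k^p$ on the balls.

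For fixed $L$ and large $k$, the tail $I(g_k1_{|y|>L})$ is at most $2$ at the origin. Its gradient is therefore at most $C/L$ on $B_{L/2}$. So a subsequence of $w_k$ converges locally uniformly to some $w$ with $w(0)=1$. Letting $L\to\infty$ gives $w=I(w^p)+c$ with a constant $c\ge0$. Finiteness of $I(w^p)$ forces $c=0$. This contradicts Lemma 2.2.

**Blow-up limits.** In both cases $u_\lambda=\lambda^\beta u(\lambda\cdot)$ is now bounded by $C|x|^{-\beta}$ on $B_{1/(2\lambda)}$. By (2.1) and dominated convergence, every sequence $\lambda_k\to0$ has a subsequence along which $u_{\lambda_k}$ converges locally uniformly away from $0$. The limit is either $0$ or a global solution.

Global solutions are positive, so the lower bound follows once we exclude the limit $0$. Suppose from now on that $u_{\lambda_k}\to0$.

**Lower bound for $p<p_*$.** Let $r_k$ be the first radius $r>\lambda_k$ with $\max_{|x|=r}|x|^\beta u=\varepsilon_0$. By Lemma 2.3, $r_k$ exists and tends to $0$. Also $r_k/\lambda_k\to\infty$. A limit of $u_{r_k}$ is then a global solution bounded by $\varepsilon_0|x|^{-\beta}$ in $B_1$. This contradicts Lemmas 2.2 and 2.3.

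**The case $p=p_*$.** By Lemma 2.3 some blow-up limit is nonzero, so $\int_{B_{1/2}}|y|^{-2a}u^p=\infty$. Consequently $h:=h_R\ge1$ in $B_R$ for a small $R$. Now (F3) gives the asymptotic symmetry; this did not use the assumption $u_{\lambda_k}\to0$.

The kernel
$$k(x,y)=c_{n,\sigma}(x\cdot\nabla_x+a)|x-y|^{-2a}=ac_{n,\sigma}\frac{|y|^2-|x|^2}{|x-y|^{2a+2}}$$
is antisymmetric, and it is locally integrable because $\sigma\ge1$. Apply $x\cdot\nabla+a$ to (2.1), multiply by $u^p$, and integrate over an annulus. We find that
$$\frac r{p+1}\int_{\partial B_r}u^{p+1}-\int_{B_r}\int_{B_R\setminus B_r}k(x,y)u(x)^pu(y)^p\,dy\,dx-\int_{B_r}u^p(ah+x\cdot\nabla h)\tag{2.3}$$
is independent of $r$. Along $r=\lambda_k$ it tends to $0$, by scaling and dominated convergence. So it vanishes identically.

Set
$$U=r^{-a}\int_{B_r}u^p,\qquad V=r^a\Big(1+\int_{B_R\setminus B_r}|y|^{-2a}u^p\Big),\qquad Z=U+V.$$
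Then $rZ'=a(V-U)$, and in particular $|rZ'|\le aZ$.

The function $|x-y|^{-2a}$ is superharmonic, so its mean over $|x|=r$ is at most $\max(r,|y|)^{-2a}$. With the asymptotic symmetry, this gives $|x|^au(x)\le CZ(|x|)$ near $0$.

We have $k\ge c|y|^{-2a}$ for $|y|\ge2|x|$. The vanishing of (2.3) therefore yields $U(r/2)V(r)\le CZ(r)^{p+1}$ for small $r$. Also $U(r)\le U(r/2)+CZ(r)^p$. Hence $UV\le CZ^{p+1}$.

At a critical point of $Z$ we have $U=V=Z/2$, so $Z\ge c>0$ there. But $Z(\lambda_k)\to0$ and $\limsup_{r\to0}Z>0$, so $Z$ has local minima with values tending to $0$. This is a contradiction. ∎

## 3. The argument of the symbol

For $\xi>0$ and $s>0$ put
$$g(s)=\operatorname{Im}\frac{\Gamma'}\Gamma\Big(s+\frac{i\xi}2\Big)=\sum_{k\ge0}\frac{\xi/2}{(s+k)^2+\xi^2/4},\qquad \mu[x,x']=\int_x^{x'}g(s)\,ds.$$
The function $g$ is positive and strictly decreasing. For $s$ in a compact set, it is bounded uniformly in $\xi$. It tends to $0$ as $\xi\to0$ and to $\pi/2$ as $\xi\to\infty$.

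The number $\mu[x,x']$ is the continuous argument of $\Gamma(x'+i\xi/2)/\Gamma(x+i\xi/2)$. In particular,
$$\mu[x,x+1]=\arctan\frac\xi{2x}.\tag{3.1}$$
For $x>0$ and $\ell,d\ge0$ define
$$D(x;\ell,d)=\mu[x,x+\ell]-\mu[x+d,x+d+\ell]=-\int_0^\ell\!\!\int_0^dg'(x+s+t)\,dt\,ds.$$
This is nonnegative, symmetric in $\ell$ and $d$, and positive if $\ell d>0$. It tends to $0$ as $\xi\to0$ and as $\xi\to\infty$.

**Lemma 3.1.** *We have $D(x;\ell,d)<\pi$ if $\min(\ell,d)\le2$, or if $x\ge1$ and $\ell+d\le11$.*

*Proof.* In the first case $D\le\mu[x,x+2]<\pi$.

For the second case we use, for $\operatorname{Re}w>0$,
$$\Big(\frac{\Gamma'}\Gamma\Big)'\big(w+\tfrac12\big)=\int_0^\infty e^{-wr}\frac{r/2}{\sinh(r/2)}\,dr=\int_{\mathbb R}\frac{\frac\pi2\operatorname{sech}^2(\pi\eta)}{w+i\eta}\,d\eta.$$
The last numerator is a probability density, and $|\operatorname{Im}(w+i\eta)^{-1}|\le1/(2\operatorname{Re}w)$. Thus $-g'(s)\le1/(2s-1)$ for $s>\frac12$.

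We may increase $\ell$ until $\ell+d=11$. Since $G(r)=r\log r$ is convex,
$$D\le\int_0^\ell\!\!\int_0^d\frac{dt\,ds}{1+2s+2t}=\frac{G(23)-G(1+2\ell)-G(1+2d)}4\le\frac{23\log23-24\log12}4<3.13.\qquad∎$$

By the definition of $\Lambda$,
$$\theta(\xi):=\arg\Lambda(-\alpha+i\xi)=D\Big(\frac{a-\alpha}2;\sigma,\alpha\Big).\tag{3.2}$$
The product formula for $\Gamma$ gives
$$\frac{|\Lambda(-\alpha+i\xi)|^2}{\Lambda(\alpha)^2}=\prod_\pm\prod_{j\ge0}\frac{1+\xi^2/(a\pm\alpha+2j)^2}{1+\xi^2/(b\pm\alpha+2j)^2}.\tag{3.3}$$
This has positive derivative for $\xi>0$, and it tends to infinity by Stirling's formula.

## 4. Proof of Theorem 1

Proposition 2.4 gives the two-sided bound. By Lemma 2.2, every blow-up limit is $|x|^{-\beta}v(\log|x|)$, where $v$ is a Lipschitz solution of (1.5) with $0<\inf v\le\sup v<\infty$. It suffices to show that $v\equiv A$ under (1.3).

**The multiplier.** Put $x=(a-\alpha)/2$, $\ell=\min(\sigma,\alpha)$ and $d=\max(\sigma,\alpha)$. If $\ell\le2$, let $Q=1$. Otherwise let
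$$Q(z)=\frac{2x+2d-z}{2x-z}\cdot\frac{2x+2+z}{2x+2+2d+z}.$$
In the latter case (3.1) gives $\arg Q(i\xi)=D(x;2,d)$. So $\theta-\arg Q(i\xi)$ equals $D(x;\ell,d)$ in the first case and $D(x+2;\ell-2,d)$ in the second.

Under (1.3), either $\ell\le4$ or $\ell-2+d<n/2-2\le11$. By Lemma 3.1, $\theta-\arg Q(i\xi)$ lies in $(0,\pi)$ for $\xi>0$. Hence the even function
$$\varpi(\xi):=\operatorname{Re}\frac{i\xi\,Q(i\xi)}{\Lambda(-\alpha+i\xi)}\quad\text{is positive for }\xi\ne0.\tag{4.1}$$

Put $r_0=2x$ and $r_1=2x+2+2d$. Partial fractions give $Q=1+\frac{c_0}{r_0-z}-\frac{c_1}{r_1+z}$ with $c_0,c_1\ge0$. Therefore
$$\partial\,Q(\partial)=\partial+c_0\Big(\frac{r_0}{r_0-\partial}-1\Big)+c_1\Big(\frac{r_1}{r_1+\partial}-1\Big).$$
Both fractions are convolutions with probability densities. So for every convex $C^1$ function $\Phi$,
$$\Phi'(v)\,\partial Q(\partial)v\le\partial Q(\partial)\Phi(v).$$

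Choose $\Phi$ with $\Phi(A)=0$ and $\Phi'(v)=f:=v^p-A^p$. Put $S=Q(\partial)K$, which satisfies $\int(1+|t|)|S|<\infty$. Since $v-A=K*f$, we obtain
$$f\,(S*f')\le\big(Q(\partial)\Phi(v)\big)'.\tag{4.2}$$

**Localization.** Let $\chi_L$ be the piecewise linear cutoff equal to $1$ on $[-L,L]$ and to $0$ outside $[-L-1,L+1]$. Put $f_L=\chi_Lf$. By Plancherel's theorem and (4.2),
$$\begin{aligned}J_L&:=\frac1{2\pi}\int\varpi|\widehat{f_L}|^2=\int f_L\,(S*f_L')\\&\le-\int(\chi_L^2)'\,Q(\partial)\Phi(v)+\iint f_L(t)S(t-s)\big[\chi_L'(s)f(s)+(\chi_L(s)-\chi_L(t))f'(s)\big]\,ds\,dt.\end{aligned}$$
The right side is bounded in $L$, because $\int|\chi_L(t-r)-\chi_L(t)|\,dt\le2|r|$. If $f(t)\to0$ as $|t|\to\infty$, it tends to $0$ by dominated convergence.

Let $\widehat\rho\in C_c^\infty(\mathbb R\setminus\{0\})$. By (4.1) and Fatou's lemma,
$$\|\rho*f\|_2^2\le C_\rho\liminf_{L\to\infty}J_L<\infty.\tag{4.3}$$
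The function $\rho*f$ is uniformly continuous, so it tends to $0$ at $\pm\infty$. Thus every limit of translates of $f$ at $\pm\infty$ has Fourier transform supported in $\{0\}$. Being bounded, such a limit is constant.

The corresponding limit of translates of $v$ is a positive constant solution of (1.5), so it equals $A$. Hence $f\to0$ at $\pm\infty$, and so $J_L\to0$. Now (4.3) gives $\rho*f=0$ for every such $\rho$. So $f$ is constant, and therefore $f=0$. ∎

## 5. Proof of Theorem 2

For $\sigma=m$ we have $\Lambda(-\alpha+z)=\prod_j(x_j+z)(y_j-z)$, and $\theta_*=\theta(\xi_*)$. Assume $\theta_*>2\pi$, which forces $m\ge5$. On $\mathbb T$ let
$$K_\xi=\prod_j\big(1+\xi\partial/x_j\big)^{-1}\big(1-\xi\partial/y_j\big)^{-1},\qquad\xi>0.$$
This is convolution with a positive continuous probability density. We introduce an artificial shift $s\in\mathbb R$ and consider
$$w=\tau_sK_\xi|w|^p.\tag{5.1}$$
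Nonzero solutions are positive and smooth. If $s\in2\pi\mathbb Z$, then $v(t)=Aw(\xi t)$ solves (1.5).

**Step 1: a continuum of solutions.** Write $w=1+\varepsilon\phi$ with $\varepsilon\ge0$ and $\phi=2\cos t+\zeta$. Here $\zeta$ lies in the space $\mathcal Z$ of real continuous functions with $\widehat\zeta(1)=0$, so $\widehat\phi(1)=1$. Equation (5.1) becomes
$$\phi=\tau_sK_\xi N,\qquad N=\frac{|1+\varepsilon\phi|^p-1}\varepsilon,\tag{5.2}$$
where $N=p\phi$ when $\varepsilon=0$. Split (5.2) into its $\mathcal Z$-component and its first Fourier coefficient. This gives a completely continuous fixed point problem for $(\zeta,\log\xi,s)\in\mathcal Z\times\mathbb R^2$, with parameter $\varepsilon$.

At $\varepsilon=0$ the equations are
$$\zeta=p\tau_sK_\xi\zeta,\qquad pe^{is}\Lambda(\alpha)=\Lambda(-\alpha+i\xi).$$
Since (3.3) has positive derivative, their solutions are $\zeta=0$, $\xi=\xi_*$, $s\in\theta_*+2\pi\mathbb Z$, and these are nondegenerate. Let $\mathcal C$ be the component of the solution set through the one with $s=\theta_*$.

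**Step 2: on $\mathcal C$, the function $\phi'$ has exactly two cyclic sign changes.** It has at least two, since $\phi$ is nonconstant. Having at most two is a closed condition and holds at the starting point. We show that it is open.

Let $f\not\equiv0$ vanish at both ends of an interval, and let $r\in\mathbb R$. By Rolle's theorem applied to $e^{rt}f$, the function $f'+rf$ has at least one more sign change there than $f$. Cutting the circle at a zero, we also see that $\partial+r$ never decreases the number of cyclic sign changes.

Suppose $\phi'$ has two cyclic sign changes and $\phi'(t_0)=\phi''(t_0)=0$. Applying two factors of $K_\xi^{-1}$ to $\phi'$ produces at least three sign changes on $(t_0,t_0+2\pi)$. So $K_\xi^{-1}\phi'$ has at least four cyclic sign changes. This is impossible, since $K_\xi^{-1}\phi'=\tau_s(pw^{p-1}\phi')$.

Hence $\phi'$ has exactly two zeros, both simple. Uniform convergence of solutions of (5.2) implies $C^2$ convergence, so openness follows.

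**Step 3: on $\mathcal C$ we have $|s-\theta(\xi)|<\pi$.** If $f'$ has exactly two cyclic sign changes, then $\widehat f(1)\ne0$. Indeed, some trigonometric polynomial of degree one has the same sign pattern as $f'$, so $f'$ cannot be orthogonal to $1$, $\cos t$ and $\sin t$.

Apply this to $f=N+c\phi$ for each $c\ge0$. It shows that $\widehat N(1)\notin(-\infty,0]$. By (5.2), $\arg\widehat N(1)\equiv\theta(\xi)-s\pmod{2\pi}$. The claim follows by connectedness.

In particular, $\mathcal C$ has no second point with $\varepsilon=0$. By (F5), $\mathcal C$ is unbounded.

**Step 4: the part of $\mathcal C$ with $s\ge2\pi$ is bounded.** On this part $\theta(\xi)>\pi$. So $\xi$ stays in a compact subset of $(0,\infty)$, and $s$ is bounded. The kernel of $K_\xi$ is then bounded above and below. Hence $w\asymp\int w^p$, which gives $w\asymp1$. Thus $\varepsilon=\widehat w(1)$ is bounded.

Also $N=q\phi$, where $q=(w^p-1)/(w-1)$, with the value $p$ at $w=1$. We have $1+\delta\le q\le C$ for some $\delta>0$.

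Suppose $\|\phi_k\|_\infty\to\infty$. By (5.2), a subsequence of $\phi_k/\|\phi_k\|_\infty$ converges in $C^1$. The limit has zero first Fourier coefficient, and its derivative has at most two sign changes. So the limit is the constant $\pm1$. This contradicts $\int\phi_k=\int q_k\phi_k$.

**Conclusion.** By Steps 3 and 4, $s$ takes a value below $2\pi$ on $\mathcal C$. It therefore takes every value $2\pi k\in[2\pi,\theta_*)$, necessarily with $\varepsilon>0$. The corresponding $v$ has least period $2\pi/\xi$, since $\widehat w(1)\ne0$. By Step 3, different $k$ give different $\xi$.

**The examples.** For $(m,n,p)=(120,510,2)$ we have $\frac{510}{270}<2<\frac{750}{270}$, $x_j=30+2j$ and $y_j=240+2j$. Comparison with integrals gives
$$\sum_j(x_j^{-2}+y_j^{-2})\le\frac1{30^2}+\frac1{240^2}+\frac12\Big(\frac1{30}-\frac1{270}+\frac1{240}-\frac1{480}\Big)<0.017.$$
Since $81\cdot0.017<\log4$, we get $\xi_*>9$. The factor containing $x_0$ alone shows $\xi_*<60$. Each term of $\theta$ is increasing for $\xi^2<x_jy_j$, hence on $[0,60]$. Therefore
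$$\theta_*\ge\theta(9)\ge9\sum_j\Big(\frac1{x_j}-\frac1{y_j}\Big)-243\sum_jx_j^{-3}\ge\frac92\log\frac92-0.08>6.6>2\pi.$$

In the regime of part 2, the numbers $x_j$, $y_j$ and $y_j-x_j$ are all comparable to $m$. Hence $\xi_*\asymp\sqrt m$ and $\theta_*\asymp\sqrt m$. ∎

## 6. The critical exponent: linear theory

From now on $p=p_*$, $\sigma\ge1$, and (1.4) holds. Note that $\alpha=0$ and $(p-1)a=2\sigma$. The function $\Lambda$ is holomorphic in $|\operatorname{Re}z|<b$. In closed substrips, $|\Lambda(z)|\asymp|z|^{2\sigma}$ for large $|z|$.

**Lemma 6.1.** *There are $\gamma=a+c\ge1$, with $0<c<1$, and a function*
$$M(z)=\lambda-z+\kappa\frac{\sigma+z}{\rho+z},\qquad\lambda\ge\sigma,\quad\rho\ge\sigma,\quad\kappa\ge0,$$
*such that $\inf_{\xi\in\mathbb R}\operatorname{Re}\big[-\Lambda(\gamma+i\xi)M(i\xi)\big]>0$.*

*Proof.* The modulus of the product is comparable to $(1+|\xi|)^{2\sigma+1}$. So it suffices to make its argument lie in $[-\frac\pi2+\epsilon,\arctan\frac\xi c]$ for all $\xi>0$, with some $\epsilon>0$. Using $\Gamma(w+1)=w\Gamma(w)$ once, we find
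$$\arg[-\Lambda(\gamma+i\xi)]=\arctan\tfrac\xi c-\mu\big[1-\tfrac c2,\sigma-\tfrac c2\big]+\mu\big[a+\tfrac c2,a+\tfrac c2+\sigma\big].$$

*Case 1: $\sigma\le3$, or $a\le3$, or $n\le26$.* Take $M(z)=n+c-2-z$. By (3.1), the argument of the product is $\arctan(\xi/c)-D_c$, where
$$D_c=D\big(1-\tfrac c2;\,\sigma-1,\,a+c-1\big).$$
If $a<1$, choose $c=1-a$. Then $D_c=0$ and $\lambda=a+2\sigma-1\ge\sigma$, and we are done. If $a\ge1$, then $\lambda\ge2\sigma$ and $D_c\ge0$. Moreover $D_0<\pi$ by Lemma 3.1.

*Case 2: $3<\sigma\le4$ and $n\ge27$.* Take $\rho=n+c-4>3\sigma$ and
$$M(z)=\frac{(\rho+2-z)(3\sigma+z)}{\rho+z}.$$
Its residue at $-\rho$ is negative, and $M(-\sigma)\ge2\sigma$. So $M$ has the required form. The argument of the product is again $\arctan(\xi/c)-D_c$, now with
$$D_c=\mu\big[1-\tfrac c2,\sigma-\tfrac c2\big]-\mu\big[a+\tfrac c2,a+\tfrac c2+\sigma-2\big]-\mu\big[\tfrac{3\sigma}2,\tfrac{3\sigma}2+1\big].$$
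Since $g$ decreases, $D_c\ge0$. By subadditivity of $\arctan$,
$$D_0<\mu[1,4]-\mu[6,7]=\pi-\arctan\tfrac2\xi-\arctan\tfrac4\xi-\arctan\tfrac6\xi+\arctan\tfrac{12}\xi\le\pi.$$

*Choice of $c$ when $a\ge1$.* In both cases $D_0\to0$ as $\xi\to0$ and as $\xi\to\infty$. Also $D_c\to D_0$ uniformly in $\xi$ as $c\to0$. So there are $\xi_0>0$ and $\epsilon\in(0,\pi/4)$ such that, for small $c$, we have $D_c\le\pi/4$ on $(0,\xi_0]$ and $D_c\le\pi-2\epsilon$ everywhere. Take $c$ so small that also $\arctan(\xi_0/c)\ge\frac\pi2-\epsilon$. ∎

Define the weighted Sobolev spaces on $\mathbb R$
$$X_\pm=e^{\pm\gamma t}H^{2\sigma+1},\qquad Y_\pm=e^{\pm\gamma t}H^1,\qquad X=\cosh(\gamma t)H^{2\sigma+1},\qquad Y=\cosh(\gamma t)H^1.$$
A smooth partition of unity gives bounded decompositions $X=X_++X_-$ and $Y=Y_++Y_-$. The space $X$ embeds in $C^2_{\rm loc}$. It contains $C_b^\infty$, the bounded functions with all derivatives bounded.

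Let $P=\Lambda(\partial)$. Shifting contours shows that $P=e^{\pm\gamma t}\Lambda(\pm\gamma+\partial)e^{\mp\gamma t}$ on $C_c^\infty$. So $P$ extends to a bounded operator $X\to Y$. Likewise, for $0<\gamma'<a$, it is an isomorphism
$$P:\cosh(\gamma't)H^{s+2\sigma}\to\cosh(\gamma't)H^s,\qquad P^{-1}=K*.\tag{6.1}$$

Put $L_q=P-q$. Call $q\in C^1(\mathbb R)$ *admissible* if
$$0\le q\le p(M_0+1)^{p-1},\qquad|q'|\le(2\sigma+\eta)q.$$
The constant $\eta>0$ is fixed by the next lemma.

**Lemma 6.2.** *If $\eta$ is small, then $L_q:X_\pm\to Y_\pm$ is invertible for all admissible $q$. The inverses $G_q^\pm$ are bounded uniformly in $q$.*

*Proof.* By reflection it suffices to treat the plus sign. Let $\psi\in H^{2\sigma+1}$ and $f=\Lambda(\gamma+\partial)\psi-q\psi$. Put $\chi=(\rho-\partial)^{-1}\psi$. Integration by parts gives
$$\int q\psi\,M(-\partial)\psi=\int\big(\lambda q-\tfrac12q'\big)\psi^2+\kappa\int q(\sigma\chi-\chi')^2+\kappa(\rho-\sigma)\int\big(\sigma q+\tfrac12q'\big)\chi^2\ge-C\eta\|\psi\|_2^2.$$
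Let $c_1>0$ be the infimum in Lemma 6.1. By Plancherel's theorem,
$$(c_1-C\eta)\|\psi\|_2^2\le-\int f\,M(-\partial)\psi\le C\|f\|_{H^1}\|\psi\|_2.$$
So $\|\psi\|_2\le C\|f\|_{H^1}$ for small $\eta$.

The equation gives $\|\psi\|_{H^{2\sigma+1}}\le C(\|f\|_{H^1}+\|\psi\|_{H^1})$. By interpolation, $\|\psi\|_{H^{2\sigma+1}}\le C\|f\|_{H^1}$. Finally, $L_0$ is invertible and $sq$ is admissible for $0\le s\le1$. The method of continuity concludes the proof. ∎

For $\phi,\psi\in C_c^\infty$ put $[\phi,\psi]=\psi P\phi-\phi P\psi$, and define the Wronskian $W(\phi,\psi)=\int_{-\infty}^0[\phi,\psi]$. Since $\int_{\mathbb R}[\phi,\psi]=0$, any decomposition $\phi=\phi_++\phi_-$ gives
$$W(\phi,\psi)=\int_{-\infty}^0[\phi_+,\psi]-\int_0^\infty[\phi_-,\psi].\tag{6.2}$$
When $\phi_\pm\in e^{\pm\gamma t}H^{2\sigma}$, the weights cancel in each integral. So $W$ extends to a bounded antisymmetric form on $\cosh(\gamma t)H^{2\sigma}$. By density, (6.2) persists, and
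$$W(\tau_t\phi,\tau_t\psi)-W(\phi,\psi)=\int_0^t[\phi,\psi].\tag{6.3}$$

**Lemma 6.3.** *For admissible $q$, the operator $L_q:X\to Y$ has a right inverse $G_q$, bounded uniformly in $q$. Its kernel has dimension two, and $W$ is nondegenerate on this kernel.*

*Proof.* Set $G_qf=G_q^+f_++G_q^-f_-$, using the partition of unity. The operators $L_{sq}$, $0\le s\le1$, form a norm-continuous family of surjections. So their kernels all have the same dimension.

If $P\phi=0$, then $f=P\phi_+=-P\phi_-$ lies in $Y_+\cap Y_-$, and $\phi=(G_0^+-G_0^-)f$. The only zeros of $\Lambda$ in $|\operatorname{Re}z|\le\gamma$ are the simple zeros $\pm a$. By the residue theorem, $\phi\in\operatorname{span}\{e^{at},e^{-at}\}$. Both exponentials belong to $\ker P$, so the dimension is two.

Let $0\ne\psi\in\ker L_q$, and choose $f\in C_c^\infty$ with $\int f\psi\ne0$. Then $\phi=G_q^+f-G_q^-f$ belongs to $\ker L_q$. Formula (6.2) gives $W(\phi,\psi)=\int f\psi\ne0$. ∎

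## 7. Proof of Theorem 3, part 1

Let $\mathcal S$ be the set of continuous solutions of (1.5) with $0<\inf v\le\sup v<\infty$.

The profile $v$ of a global solution that is unbounded near $0$ belongs to $\mathcal S$. Indeed, the Kelvin transform is also unbounded near $0$, by (F2). So Lemma 2.2 and Proposition 2.4 apply at both ends.

By bootstrapping, $\mathcal S\subset C_b^\infty$. By Lemma 2.2, every $v\in\mathcal S$ satisfies $v\le M_0$ and $|v'|\le av$. Hence $\mathcal S$ is contained in
$$\mathcal A=\{w\in X:\ 0<w\le M_0+1,\ \ (p-1)|w'|\le(2\sigma+\eta)w\}.$$
For $w\in\mathcal A$ put $F(w)=Pw-w^p\in Y$.

### The energy

The form $\mathcal B(\phi,\psi)=W(\phi',\psi)-\psi(0)P\phi(0)$ is bounded on $X$. On $C_c^\infty$ it equals $-\int_{-\infty}^0(\phi'P\psi+\psi'P\phi)$. So it is symmetric and invariant under $t\mapsto-t$. Define the $C^2$ function
$$H(w)=\tfrac12\mathcal B(w,w)+\tfrac1{p+1}|w(0)|^{p+1}$$
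on $X$. Then, for $w\in\mathcal A$ and $v\in\mathcal S$,
$$\frac d{dt}H(\tau_tw)=-w'(t)F(w)(t),\qquad dH_v(\phi)=W(v',\phi).\tag{7.1}$$
In particular, $H$ is constant on translation orbits in $\mathcal S$. Also $H(A)=E_0$ and $dH_A=0$.

By (3.3) there is a unique $\omega>0$ with $\Lambda(i\omega)=pA^{p-1}$. By Lemma 6.3, the kernel of $L_{pA^{p-1}}$ is spanned by $\cos\omega t$ and $\sin\omega t$. Formula (6.3) gives
$$W(e^{zt},e^{z't})=\frac{\Lambda(z)-\Lambda(z')}{z+z'}.$$
Let $z=i\omega$ and $z'\to-i\omega$. For $\phi=c_1\cos\omega t+c_2\sin\omega t\ne0$ we obtain
$$d^2H_A(\phi,\phi)=W(\phi',\phi)=\frac\omega2(c_1^2+c_2^2)\,\frac d{d\xi}\Lambda(i\xi)\Big|_{\xi=\omega}>0.\tag{7.2}$$

### Compactness

Every sequence $v_k\in\mathcal S$ has a locally uniformly convergent subsequence. Applying (6.1) with $s=0$ and then with $s=1$ shows that this subsequence converges in $X$. Hence $H$ is bounded on $\mathcal S$.

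If $\inf v_k\to0$, then suitable translates tend to $0$, because $|v_k'|\le av_k$. So $H(v_k)\to0$. Consequently,
$$\{v\in\mathcal S:H(v)\in J\}\text{ is compact in }X\text{ for every closed set }J\not\ni0.\tag{7.3}$$

### Local rigidity

Unlabelled norms are those of $X$.

**Lemma 7.1.** *Let $w_k\ne\tilde w_k$ in $\mathcal A$ both converge in $X$ to $v\in\mathcal S$. Assume $\|F(w_k)-F(\tilde w_k)\|_Y=o(\|w_k-\tilde w_k\|)$. Then a subsequence of $\phi_k=(w_k-\tilde w_k)/\|w_k-\tilde w_k\|$ converges in $X$ to an element of $\ker L_q$, where $q=pv^{p-1}$.*

*Proof.* The functions
$$q_k=p\int_0^1(sw_k+(1-s)\tilde w_k)^{p-1}ds$$
are admissible and converge to $q$ in $C^1_{\rm loc}$. By assumption, $L_{q_k}\phi_k\to0$ in $Y$.

Let $e_1,e_2$ be a basis of $\ker L_q$. By dominated convergence, $L_{q_k}e_i=(q-q_k)e_i\to0$ in $Y$. So the elements $e_i^k=e_i-G_{q_k}L_{q_k}e_i$ of $\ker L_{q_k}$ converge to $e_i$. By Lemma 6.3 they form a basis of that kernel for large $k$.

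Now $\phi_k-G_{q_k}L_{q_k}\phi_k=\phi_k+o(1)$ is a combination of $e_1^k$ and $e_2^k$ with bounded coefficients. The claim follows. ∎

**Lemma 7.2.**

*(a) Let $v\in\mathcal S$ and $v'(t_0)\ne0$. For $w,\tilde w\in\mathcal A$ near $v$,*
$$\|w-\tilde w\|\le C\big(|w(t_0)-\tilde w(t_0)|+|H(w)-H(\tilde w)|+\|F(w)-F(\tilde w)\|_Y\big).$$
*In particular, two elements of $\mathcal S$ near $v$ with equal energy differ by a small translation.*

*(b) For $w\in\mathcal A$ near $A$, we have $\|w-A\|^2\le C\big(|H(w)-E_0|+\|F(w)\|_Y^2\big)$.*

*(c) Two nonconstant elements of $\mathcal S$ near $A$ coincide if they have equal energy and both attain their maximum at $0$.*

*Proof.* (a) Otherwise Lemma 7.1 and (7.1) give a unit vector $\phi\in\ker L_q$ with $\phi(t_0)=0$ and $W(v',\phi)=0$. Since $v'\in\ker L_q$, Lemma 6.3 shows that $\phi$ is a multiple of $v'$. This contradicts $\phi(t_0)=0$. For the last statement, translate both solutions so that they take the value $v(t_0)$ at $t_0$.

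(b) Otherwise Lemma 7.1 and Taylor's formula give a unit vector $\phi$ in the kernel at $A$ with $d^2H_A(\phi,\phi)=0$. This contradicts (7.2).

(c) Suppose such pairs $v_k\ne\tilde v_k$ converge to $A$. Put $e=\cos\omega t/\|\cos\omega t\|$. At $0$, both solutions have zero first derivative and nonpositive second derivative. By Lemma 7.1, along a subsequence,
$$v_k-A=\epsilon_k(e+o(1)),\qquad\tilde v_k-A=\tilde\epsilon_k(e+o(1)),\qquad v_k-\tilde v_k=\delta_k(e+o(1)),$$
with $\epsilon_k,\tilde\epsilon_k>0$ and $\delta_k\ne0$. Integrating $dH$ along the segment from $\tilde v_k$ to $v_k$ gives
$$H(v_k)-H(\tilde v_k)=\tfrac12\delta_k(\epsilon_k+\tilde\epsilon_k)\big(d^2H_A(e,e)+o(1)\big)\ne0.$$
This contradicts the equality of the energies. ∎

### Periodicity

Let $v\in\mathcal S$ be nonconstant. Choose $t_k\to\infty$ with $\tau_{t_k}v\to v_\infty\in\mathcal S$. Then $H(v_\infty)=H(v)$.

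If $v_\infty=A$, Lemma 7.2(b) gives $v\equiv A$. So $v_\infty$ is nonconstant. By Lemma 7.2(a), $\tau_{t_k}v=\tau_{s_k}v_\infty$ for large $k$, with $|s_k|\le1$. Two distant indices show that $v$ is periodic.

### Continuation in the energy

Translate $v$ so that $v'(0)\ne0$, and write $v=y_0(\nu_0\,\cdot)$ with $y_0$ defined on $\mathbb T$. Near $(y_0,\nu_0,0)$ consider the $C^1$ map
$$(y,\nu,\delta)\longmapsto\big(\Lambda(\nu\partial)y-y^p+\delta y',\ \ y(0),\ \ H(y(\nu\,\cdot))\big)$$
from $H^{2\sigma+2}(\mathbb T)\times\mathbb R^2$ to $H^2(\mathbb T)\times\mathbb R^2$. Its derivative is Fredholm of index zero. For all $y$ and $\nu$,
$$\int_{\mathbb T}y'\big(\Lambda(\nu\partial)y-y^p\big)=0.\tag{7.4}$$

Let $(\dot y,\dot\nu,\dot\delta)$ lie in the kernel of the derivative. Differentiating (7.4) gives $\dot\delta=0$. Then
$$\phi(t)=\dot y(\nu_0t)+\dot\nu\,t\,y_0'(\nu_0t)$$
belongs to $\ker L_{pv^{p-1}}$ and satisfies $W(v',\phi)=0$. So $\phi$ is a multiple of $v'$. Boundedness gives $\dot\nu=0$, and then $\dot y(0)=0$ gives $\dot y=0$.

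The inverse function theorem therefore applies. By (7.4), $\delta=0$ whenever the first component vanishes. So every nonconstant orbit belongs to a continuous family of nonconstant orbits, parametrized by all nearby energies.

### Counting orbits

Let $\mathcal N(E)$ be the number of nonconstant orbits of energy $E$. On $\mathbb R\setminus\{E_0,0\}$ it is finite and upper semicontinuous, by (7.3) and Lemma 7.2(a). By continuation it is also lower semicontinuous there, so it is locally constant.

Since $H$ is bounded on $\mathcal S$, we have $\mathcal N=0$ outside $[E_0,0]$. Continuation then gives $\mathcal N(E_0)=\mathcal N(0)=0$.

By (7.3), the solutions of energy $E$ converge to $A$ as $E\downarrow E_0$. Lemma 7.2(c) gives $\mathcal N\le1$ near $E_0$, hence on all of $(E_0,0)$. By (F4), $\mathcal N=1$ on this interval.

Reflection preserves $H$, so it maps each orbit to itself. Hence each orbit contains an even function $v_E$. ∎

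## 8. Proof of Theorem 3, part 2

By Proposition 2.4, $u\asymp|x|^{-a}$ and $u=\bar u(1+O(|x|))$. Put $v(t)=e^{at}\bar u(e^t)$. We must show that $v(t)=v_E(t+s)+O(e^t)$ as $t\to-\infty$.

**An approximate solution on $\mathbb R$.** By (2.1) and interior regularity, all derivatives of $v$ are bounded near $-\infty$. Every limit of $\tau_tv$ as $t\to-\infty$ belongs to $\mathcal S$.

Choose a large $T$ for which $v$ is $C^1$-close on $[-T,-T+1]$ to an element of $\mathcal S$, and glue the two on this interval. The limits satisfy $v\le M_0$ and $(p-1)|v'|\le2\sigma v$, and they have a common positive lower bound. For $T$ large we therefore get $w\in\mathcal A\cap C_b^\infty$ with $\inf w>0$ and $w=v$ on $(-\infty,-T]$.

Put $\tilde u=|x|^{-a}w(\log|x|)$. By (6.1) and (F1),
$$(-\Delta)^\sigma\tilde u=|x|^{-b}(Pw)(\log|x|).$$
The difference $\tilde u-\bar u$ belongs to $\mathcal L_\sigma$ and vanishes near $0$. So its fractional Laplacian is bounded near $0$. Moreover, by Taylor's formula,
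$$(-\Delta)^\sigma\bar u=\overline{u^p}=\bar u^p\big(1+O(|x|^2)\big).$$
Since $b>2$, the error $f=F(w)\in C_b^\infty$ is $O(e^{2t})$ at $-\infty$. Interpolation with the bound on its fourth derivative gives $f'=O(e^{3t/2})$. Because $\gamma\ge1$,
$$\|\tau_tf\|_Y^2\le Ce^{2t}\int_{\mathbb R}e^{-2s}\big(f^2+f'^2\big)\,ds\le Ce^{2t}.\tag{8.1}$$

By (7.1), $H(\tau_tw)$ has a limit $E$ as $t\to-\infty$, and
$$|H(\tau_tw)-E|\le Ce^t\sup_{s\le t}|w'(s)|.\tag{8.2}$$
The translates of $w$ are precompact in $X$, and their limits at $-\infty$ are elements of $\mathcal S$ of energy $E$. By part 1, $E\in[E_0,0)$ and $\tau_tw$ approaches the orbit of $v_E$.

**The case $E=E_0$.** Put $d(t)=\sup_{s\le t}\|\tau_sw-A\|$. Lemma 7.2(b), (8.1) and (8.2) give
$$d(t)^2\le C\big(e^td(t)+e^{2t}\big).$$
Hence $d(t)\le Ce^t$.

**The case $E>E_0$.** Cover the compact orbit of $v_E$ by finitely many neighborhoods as in Lemma 7.2(a). In each, compare $\tau_{-k}w$ with the nearby translate of $v_E$ that has the same value at $t_0$. By (8.1) and (8.2), for large integers $k$ there are $s_k$ with
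$$\|\tau_{-k}(w-\tau_{s_k}v_E)\|\le Ce^{-k}.$$
Since $\tau_1$ is bounded on $X$,
$$\|\tau_{s_k-k}v_E-\tau_{s_{k+1}-k}v_E\|\le Ce^{-k}.$$

Let $T_E$ be the least period of $v_E$. The map $s\mapsto\tau_sv_E$ is a $C^1$ embedding of $\mathbb R/T_E\mathbb Z$ into $X$. So $s_{k+1}-s_k=O(e^{-k})$ modulo $T_E$. Hence $s_k=s+O(e^{-k})$ modulo $T_E$ for some $s$. It follows that $w(t)=v_E(t+s)+O(e^t)$. ∎
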